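\documentclass[12pt,a4paper]{amsart}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Stably rational irrational threefolds without third cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth complex projective threefolds $X$ with $H^3(X,\mathbb Z)=0$ that are irrational although $X\times\mathbb P^2$ is rational. Zariski's problem therefore has a negative answer even for threefolds whose intermediate Jacobian is zero. The examples belong to a family indexed by the rational functions of one variable, and we determine exactly which members of this family are rational. As an application, we obtain uncountably many birational types of such threefolds in a single deformation class.
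\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Zariski's problem asks whether a stably rational variety must be rational.\footnote{The ground field is $\mathbb C$ unless another one is named.} Beauville--Colliot-Th\'el\`ene--Sansuc--Swinnerton-Dyer \cite{BCSS} found counterexamples of dimension three and proved their irrationality with the intermediate Jacobian. This leaves open whether the difference between rationality and stable rationality of a threefold is always visible in its third cohomology. We study this question with quantum cohomology.

A variety $X$ is \emph{stably rational} if $X\times\mathbb P^n$ is rational for some $n$. For a smooth projective threefold, the group $H^3(X,\mathbb Z)$ carries both classical transcendental obstructions to rationality. Its torsion is the invariant of Artin--Mumford \cite{AM}, and its free part defines the intermediate Jacobian used by Clemens--Griffiths \cite{CG}. Sarkisov \cite{Sarkisov} showed that a conic bundle over a rational surface can be irrational even when this group is zero.

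We show that the two phenomena occur together:

\begin{maintheorem}\label{thm:main-intro}
For every integer $e\geq1$, the hypersurface
\[
y^2-(t^2-4)z^2=(x^3-3x-t)(x+t^e)
\]
in $\mathbb A^4$ has a smooth projective model $X_e$ such that
\[
H^3(X_e,\mathbb Z)=0,\qquad
X_e\times\mathbb P^2\text{ is rational},\qquad
X_e\text{ is irrational}.
\]
The threefolds $X_e$ are pairwise non-birational.
\end{maintheorem}

For $e=1$, the equation defines an open subset of a singular quartic double solid.

The proof rests on two known theorems. Stable rationality comes from the theorem on Ch\^atelet surfaces of \cite{BCSS}, as sharpened by Shepherd-Barron \cite{SB}. Irrationality comes from the quantum cohomology calculation by which Cavenaghi--Katzarkov--Pomerleano--Zhang \cite{CKPZ} proved Shokurov's conjecture on conic bundles. Our contribution is a family to which both theorems apply and whose third cohomology vanishes, together with an exact calculation of its standard models.

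\subsection{The discriminant calculation}

Let $u=p/q\in\mathbb C(t)$, where $p,q\in\mathbb C[t]$ are coprime and $q\neq0$. Consider the threefold
\begin{equation}\label{eq:Vu}
V_u:\qquad y^2-(t^2-4)z^2=(x^3-3x-t)\bigl(q(t)x-p(t)\bigr).
\end{equation}
Put $\deg u:=\max(\deg p,\deg q)$, and define
\begin{equation}\label{eq:height}
\varepsilon(u):=\#\{c\in\{2,-2\}: u(c)=c\},\qquad
h(u):=\deg u-\varepsilon(u).
\end{equation}
The integer $h(u)$ decides the rationality of $V_u$.

\begin{maintheorem}\label{thm:family-intro}
For every $u\in\mathbb C(t)$, the threefold $V_u$ has a smooth projective model $X_u$ such that $H^3(X_u,\mathbb Z)=0$ and $X_u\times\mathbb P^2$ is rational. Moreover,
\[
X_u\text{ is rational}\quad\Longleftrightarrow\quad h(u)\leq0.
\]
If $h(u)\geq1$ and $X_u$ is birational to $X_{u'}$, then $h(u')=h(u)$.
\end{maintheorem}

The argument has two parts. We first regard $V_u$ as a conic bundle over the $(t,x)$-plane and resolve its discriminant. The cubic $x^3-3x-t$ is chosen because its splitting field is a rational function field: one can take $x=s+s^{-1}$ and $t=s^3+s^{-3}$. As a result, the discriminant of the standard model $X_u\to S$ is a cycle $\Delta$ of rational curves, however large the degree of $u$ may be. This makes the third Betti number zero.

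We then follow the class $2K_S+\Delta$ through the resolution. It is a pullback at every step, and at the end it equals $h(u)-1$ times a fiber. For $h(u)\geq1$ it is therefore nef. Quantum multiplication by the Euler vector field then has an eigenvalue of multiplicity $3h(u)+9$, and this number is a birational invariant.

\subsection{Birational consequences}

In \cite{BCSS}, birational types can be separated by the moduli of the intermediate Jacobian. Our threefolds have no Hodge-theoretic moduli, and their quantum cohomology is constant in smooth families. Their birational type varies nevertheless, as one sees by letting $h(u)$ drop in a limit.

\begin{maincorollary}\label{cor:uncountable-intro}
There are uncountably many pairwise non-birational smooth projective threefolds $X$, all deformation equivalent to one another, such that $H^3(X,\mathbb Z)=0$ and $X\times\mathbb P^2$ is rational.
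\end{maincorollary}

Popov \cite{Popov} observed that counterexamples to Zariski's problem give nonlinearizable tori in Cremona groups. In our setting, his observation yields the following statement.

\begin{maincorollary}\label{cor:tori-intro}
The group $\operatorname{Bir}(\mathbb P^5)$ has uncountably many conjugacy classes of two-dimensional maximal tori whose field of invariants has a smooth projective model with $H^3(-,\mathbb Z)=0$.
\end{maincorollary}

Let us compare these results with earlier work. The threefolds of \cite{BCSS} are also Ch\^atelet surfaces over $\mathbb C(t)$. There the cubic is required to define a curve of sufficiently large genus, so that the theory of Prym varieties applies. More recently, Tschinkel--Zhang \cite{TZ} constructed stably rational smooth cubic threefolds, which are irrational by \cite{CG}. In both constructions the intermediate Jacobian is not a product of Jacobians of curves. Sarkisov's examples \cite{Sarkisov} are irrational by birational rigidity, and his method says nothing about their stable rationality. We know of no earlier stably rational irrational threefold that satisfies the Clemens--Griffiths criterion.

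Two related questions are not settled here. We do not decide whether an irrational threefold can become rational after multiplication by a single $\mathbb P^1$. Nor do we decide whether a very general deformation of $X_e$ is stably rational.

\subsection{Organization of the paper}
Section~\ref{sec:background} collects the results on quantum cohomology and conic bundles that we use. Section~\ref{sec:models} constructs the standard model of $V_u$ and computes its invariants. Theorems~\ref{thm:family-intro} and~\ref{thm:main-intro} are proved in Section~\ref{sec:rationality}, and Corollaries~\ref{cor:uncountable-intro} and~\ref{cor:tori-intro} in Section~\ref{sec:families}.

\section{Background on quantum cohomology and conic bundles}
\label{sec:background}

\subsection{Multiplicities of the Euler operator}

We follow the conventions of \cite[Section~2]{CKPZ}. For a smooth projective variety $X$, let $\mathbb K_X$ be an algebraic closure of the fraction field of the reduced big Novikov ring. The big quantum product makes
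\[
H^{\mathrm{even}}(X,\mathbb Q)\otimes_{\mathbb Q}\mathbb K_X
\]
a finite-dimensional commutative algebra. Let $\kappa_X$ be multiplication by the Euler vector field on this algebra. We write $\operatorname{Mult}(X)$ for the multiset of algebraic multiplicities of the distinct eigenvalues of $\kappa_X$, and $m(X)$ for its largest element. The elements of $\operatorname{Mult}(X)$ add up to $\dim H^{\mathrm{even}}(X,\mathbb Q)$.

The next statement is a consequence of Iritani's blowup theorem. It underlies the theory of Hodge atoms of Katzarkov--Kontsevich--Pantev--Yu, and Cai used it in this numerical form.

\begin{proposition}[{\cite{Iritani}; see \cite{KKPY} and \cite[Section~5]{Cai}}]\label{prop:blowup}
Let $\widetilde X$ be the blowup of a smooth projective threefold $X$ along a smooth connected subvariety $Z$ of codimension $r\geq2$. Then $\operatorname{Mult}(\widetilde X)$ is the union of $\operatorname{Mult}(X)$ and $r-1$ copies of $\operatorname{Mult}(Z)$.
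\end{proposition}

\begin{remark}
Iritani's theorem identifies the Euler operator of $\widetilde X$ with the direct sum of those of $X$ and of $r-1$ copies of $Z$, after an extension of coefficients and an invertible change of parameters. Each summand has its own unit parameter, which translates its eigenvalues. Eigenvalues of different summands are therefore distinct.
\end{remark}

\begin{corollary}\label{cor:invariant}
The number $\max(m(X),2)$ is a birational invariant of smooth projective threefolds. It equals $2$ if $X$ is rational.
\end{corollary}
\begin{proof}
By weak factorization \cite{AKMW}, it suffices to treat the blowup of a point or of a smooth connected curve $Z$. Since $\dim H^{\mathrm{even}}(Z,\mathbb Q)\leq2$, Proposition~\ref{prop:blowup} shows that only multiplicities at most two are added. For $\mathbb P^3$, the four eigenvalues are already distinct in small quantum cohomology, so $m(\mathbb P^3)=1$.
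\end{proof}

\subsection{Standard conic bundles}

Let $S$ be a smooth projective rational surface, with Picard number $\rho_S$. A conic bundle $\pi:X\to S$ is \emph{standard} if $\pi$ is flat, $X$ is smooth and projective, and $\rho(X/S)=1$. Let $\Delta$ be its discriminant curve. If $\Delta\neq\emptyset$, then
\begin{equation}\label{eq:betti}
\dim H^{\mathrm{even}}(X,\mathbb Q)=2\rho_S+4,\qquad
b_3(X)=2p_a(\Delta)-2;
\end{equation}
see \cite[Section~3.1]{CKPZ} and \cite[Lemma~3.6]{Prokhorov}.

\begin{proposition}[{\cite[Theorem~3.1 and Corollary~4.3]{CKPZ}}]\label{prop:ckpz}
Let $X\to S$ be a standard conic bundle over a smooth projective rational surface.
\begin{enumerate}
\item[\textup{(i)}] If $2K_S+\Delta$ is nef, then $\kappa_X$ has an eigenvalue of multiplicity exactly $\rho_S+2$.
\item[\textup{(ii)}] If $|2K_S+\Delta|=\emptyset$ and $b_3(X)=0$, then $X$ is rational.
\end{enumerate}
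\end{proposition}

Part (ii) is the classical direction of Shokurov's criterion; compare \cite{Prokhorov}. In part (i), the eigenvalue accounts for half of the even cohomology, by \eqref{eq:betti}. Hence
\begin{equation}\label{eq:max}
m(X)=\rho_S+2\qquad\text{whenever $2K_S+\Delta$ is nef}.
\end{equation}

\subsection{Residues}

For $a,g\in\mathbb C(S)^\times$, the conic $y^2-az^2=gw^2$ is determined by its class $\alpha=(a,g)\in\operatorname{Br}(\mathbb C(S))$. Let $D\subset S$ be a prime divisor, with valuation $v$. The residue of $\alpha$ along $D$ is
\begin{equation}\label{eq:residue}
\partial_D\alpha=\left.\frac{a^{v(g)}}{g^{v(a)}}\right|_D
\in\mathbb C(D)^\times/(\mathbb C(D)^\times)^2.
\end{equation}
The usual sign is omitted because $-1$ is a square. We call $D$ \emph{ramified} if $\partial_D\alpha\neq1$. The residue then defines a double cover of the normalization of $D$, its \emph{residue cover}. The \emph{ramification divisor} is the sum of the ramified curves. Since $\operatorname{Br}(S)=0$, the residues determine $\alpha$ \cite{AM}.

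A double cover $\widetilde\Delta\to\Delta$ of connected nodal curves is \emph{admissible} if the fixed points of its involution are exactly the nodes of $\widetilde\Delta$, and these map onto the nodes of $\Delta$. We use the following existence theorem of Artin--Mumford and Sarkisov.

\begin{proposition}[{\cite{AM,Sarkisov}; see \cite[Sections~3.8--3.10]{Prokhorov}}]\label{prop:existence}
Let $\Delta$ be a connected reduced normal crossing curve on a smooth projective rational surface $S$, with an admissible double cover $\widetilde\Delta\to\Delta$. There is a standard conic bundle $X\to S$ with discriminant $\Delta$ whose residue covers are the normalizations of the components of $\widetilde\Delta$.
\end{proposition}

\section{Standard models of the threefolds}
\label{sec:models}

Fix $u=p/q$ as in \eqref{eq:Vu}, and abbreviate $e=\deg u$, $\varepsilon=\varepsilon(u)$ and $h=h(u)$. Let $S_0=\mathbb P^1\times\mathbb P^1$, with affine coordinates $t,x$. We write $F$ for the class of a curve $t=\mathrm{const}$ and $H$ for the class of a curve $x=\mathrm{const}$. The same letters denote their pullbacks to blowups of $S_0$. The aim of this section is the following result.

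\begin{theorem}\label{thm:model}
The threefold $V_u$ is birational to a standard conic bundle $X_u\to S$, where $S$ is an iterated blowup of $S_0$. Its discriminant $\Delta$ is a cycle of smooth rational curves, and
\[
\rho_S=3h+7,\qquad 2K_S+\Delta\sim(h-1)F.
\]
\end{theorem}

\subsection{The ramification divisor}

Put
\[
a:=t^2-4,\qquad f:=x^3-3x-t,\qquad \ell:=qx-p,\qquad g:=f\ell,
\]
and let $\alpha=(a,g)$. Let $C$ and $\Gamma$ be the closures in $S_0$ of $\{f=0\}$ and $\{\ell=0\}$. The first is a graph over the $x$-line, and the second is a graph over the $t$-line. Both are therefore smooth and rational, and $\Gamma$ is transverse to every curve $t=\mathrm{const}$. Their classes are
\begin{equation}\label{eq:classes}
C\sim F+3H,\qquad \Gamma\sim eF+H,\qquad C\cdot\Gamma=3e+1.
\end{equation}

Let $F_\pm=\{t=\pm2\}$. The identities
\begin{equation}\label{eq:chebyshev}
x^3-3x-2=(x-2)(x+1)^2,\qquad x^3-3x+2=(x+2)(x-1)^2
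\end{equation}
show that $C$ meets $F_\pm$ in the two points
\[
A_\pm:\ (t,x)=(\pm2,\pm2),\qquad B_\pm:\ (t,x)=(\pm2,\mp1).
\]
The intersection is transverse at $A_\pm$ and is a simple tangency at $B_\pm$.

\begin{lemma}\label{lem:residues}
\leavevmode
\begin{enumerate}
\item[\textup{(i)}] On any blowup of $S_0$, a curve on which $t$ takes a constant value $t_0\in\mathbb P^1\setminus\{2,-2\}$ is unramified.
\item[\textup{(ii)}] The curves $C$ and $\Gamma$ are ramified. The residue cover of $C$ is branched exactly at $A_+$ and $A_-$. That of $\Gamma$ is branched exactly at $\Gamma\cap F_+$ and $\Gamma\cap F_-$.
\item[\textup{(iii)}] The curve $F_\pm$ is ramified if and only if $u(\pm2)\neq\pm2$. Its residue cover is then branched exactly at $A_\pm$ and $\Gamma\cap F_\pm$.
\item[\textup{(iv)}] No other curve on $S_0$ is ramified. The ramification divisor $R_0$ on $S_0$ satisfies
\[
2K_{S_0}+R_0\sim(h-1)F.
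\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $t_0$ is finite, then $a$ restricts to a nonzero constant on the curve. If $t_0=\infty$, the same holds for $a/t^2$, which defines the same Brauer class. In both cases \eqref{eq:residue} is a nonzero constant, and hence a square.

(ii) Along either curve we have $v(a)=0$ and $v(g)=1$, so the residue is the restriction of $a$. On $\Gamma$, with coordinate $t$, this is $t^2-4$. On $C$, with coordinate $x$, it is $(x^2-4)(x^2-1)^2$ by \eqref{eq:chebyshev}.

(iii) Along $F_\pm$ we have $v(a)=1$. We also have $v(g)=0$, since $p$ and $q$ are coprime. By \eqref{eq:chebyshev}, the residue is
\[
(x\mp2)\bigl(q(\pm2)x-p(\pm2)\bigr)
\]
modulo squares. It is a square exactly when $u(\pm2)=\pm2$. Otherwise, it has odd order exactly at $x=\pm2$ and $x=u(\pm2)$, where the value $u(\pm2)=\infty$ is allowed.

(iv) The only remaining curve along which $a$ or $g$ has a zero or a pole is $\{x=\infty\}$. There $v(a)=0$ and $v(g)=-4$, so it is unramified. Thus $R_0$ consists of $C$, $\Gamma$ and $2-\varepsilon$ of the curves $F_\pm$. By \eqref{eq:classes},
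\[
2K_{S_0}+R_0\sim-4F-4H+(F+3H)+(eF+H)+(2-\varepsilon)F=(e-\varepsilon-1)F.
\qedhere
\]
\end{proof}

\subsection{Resolving the ramification divisor}

Let $R$ be the ramification divisor of $\alpha$ on a blowup $S'$ of $S_0$. Let $\sigma:S''\to S'$ be the blowup of a point of multiplicity $\mu$ on $R$, with exceptional curve $E$. Put $\delta=1$ if $E$ is ramified, and $\delta=0$ otherwise. The ramification divisor $R''$ on $S''$ then satisfies
\begin{equation}\label{eq:crepant}
2K_{S''}+R''\sim\sigma^*(2K_{S'}+R)+(2-\mu+\delta)E.
\end{equation}
We call $\sigma$ \emph{crepant} if $(\mu,\delta)$ is $(2,0)$ or $(3,1)$, so that the last term vanishes. Below, a curve and its strict transform have the same name.

\begin{proposition}\label{prop:resolution}
There is a composition $S\to S_0$ of $3h+5$ crepant blowups such that the ramification divisor $\Delta$ on $S$ is a cycle of smooth rational curves meeting transversely. The residue cover of each component of $\Delta$ is branched exactly at the two nodes of $\Delta$ on that component.
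\end{proposition}
\begin{proof}
For $t_0\in\mathbb P^1$, let $k(t_0)$ be the sum of the local intersection numbers of $C$ and $\Gamma$ over $t_0$. By \eqref{eq:classes}, these numbers add up to $3e+1$.

Suppose first that $t_0\neq\pm2$. The smooth curves $C$ and $\Gamma$ are separated over $t_0$ by $k(t_0)$ blowups of common points. The exceptional curves are unramified by Lemma~\ref{lem:residues}(i). Each center is thus a double point of the ramification divisor, and each blowup is crepant.

The substitution $(t,x)\mapsto(-t,-x)$ exchanges $F_+$ and $F_-$ and replaces $u(t)$ by $-u(-t)$. It therefore remains to treat $t_0=2$. Put $\tau=t-2$ and $\xi=x+1$, so that
\[
a=\tau(\tau+4),\qquad f=\xi^2(\xi-3)-\tau.
\]
A function that is a unit at a point restricts to a nonzero constant on every exceptional curve over that point. Such factors can be dropped from \eqref{eq:residue}. We distinguish three cases.

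\smallskip
\emph{Case 1: $u(2)\notin\{2,-1\}$.} Here $k(2)=0$. The points $A_+$ and $\Gamma\cap F_+$ are nodes of $R_0$, and we leave them alone. At $B_+$, the function $\ell$ is a unit, and $C$ is simply tangent to $F_+$.

Blow up $B_+$. Along the exceptional curve we have $v(\tau)=v(f)=1$, and $f/\tau$ restricts to $-1$. This curve is therefore unramified. Next, blow up the point on it where $C$ and $F_+$ meet. Along the new exceptional curve we have $v(\tau)=v(f)=2$, so it is unramified too. Both blowups are crepant, and they separate $C$ from $F_+$ over $B_+$. Over $t=2$, the ramification divisor now joins $C$ to $\Gamma$ by the chain
\[
C,\quad F_+,\quad\Gamma.
\]

\smallskip
\emph{Case 2: $u(2)=-1$.} Now $\Gamma$ passes through $B_+$. It is transverse to $F_+$, and hence to $C$, so $k(2)=1$. Up to a nonzero constant, the linear part of $\ell$ at $B_+$ is $\xi-c\tau$ for some $c\in\mathbb C$.

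Blow up the triple point $B_+$, and call the exceptional curve $E_1$. Along it $v(a)=1$ and $v(g)=2$. The residue is the class of $g/\tau^2$, which is the class of
\[
\xi/\tau-c.
\]
Thus $E_1$ is ramified, and the blowup is crepant. The residue cover of $E_1$ is branched at $\Gamma\cap E_1$ and at the point $\tau/\xi=0$. At the latter point, $C$, $F_+$ and $E_1$ meet pairwise transversely.

Blow up this triple point, and call the exceptional curve $E_2$. Along it
\[
v(\xi)=1,\qquad v(\tau)=2,\qquad v(f)=2,\qquad v(\ell)=1.
\]
Since $v(g)$ is odd, the residue is the class of the coordinate $\tau/\xi^2$ on $E_2$. Thus $E_2$ is ramified, and this blowup is crepant as well. The residue cover is branched at $E_2\cap F_+$ and $E_2\cap E_1$, where $\tau/\xi^2$ equals $0$ and $\infty$, respectively.

The curve $C$ meets $E_2$ transversely at $\tau/\xi^2=-3$. Blow up this double point. Along the exceptional curve we have $v(\tau)=2$, $v(f)=3$ and $v(\ell)=1$. Both $v(a)$ and $v(g)$ are even, so the curve is unramified and the blowup is crepant. After these three blowups, the chain over $t=2$ is
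\[
C,\quad F_+,\quad E_2,\quad E_1,\quad\Gamma.
\]

\smallskip
\emph{Case 3: $u(2)=2$.} The curve $F_+$ is unramified, so $B_+$ is a smooth point of $R_0$. The curves $C$ and $\Gamma$ meet at $A_+$ with multiplicity $k=k(2)\geq1$. The functions $\tau$ and $f$ are local coordinates at $A_+$. Up to a unit,
\[
\ell=f-\varphi(\tau),
\]
where $\varphi$ vanishes to order exactly $k$.

Blow up the common point of $C$ and $\Gamma$ repeatedly, $k-1$ times in all. For $1\leq j\leq k-1$, the $j$th exceptional curve has $v(\tau)=1$ and $v(f)=v(\ell)=j$. Its residue is the class of $g/\tau^{2j}$, which restricts to a constant multiple of $(f/\tau^j)^2$. All these curves are therefore unramified, and the blowups are crepant. Afterwards $C$ and $\Gamma$ meet transversely at one point over $t=2$, and the chain is
\[
C,\quad\Gamma.
\]

\smallskip
Let $S$ be the resulting surface. The ramification divisor on $S$ is the union of two chains from $C$ to $\Gamma$, one over $t=2$ and one over $t=-2$. It is therefore a cycle. Lemma~\ref{lem:residues} and the calculation in Case~2 show that the branch points of the residue covers are exactly its nodes.

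We finally count the blowups. Over $t_0\neq\pm2$ we used $k(t_0)$ of them. Over $t_0=\pm2$ we used $k(t_0)+2$ in Cases~1 and~2, and $k(t_0)-1$ in Case~3. Since Case~3 occurs $\varepsilon$ times, the total is
\[
(3e+1)+4-3\varepsilon=3h+5.
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:model}}

Take $S$ and $\Delta$ from Proposition~\ref{prop:resolution}. Then $\rho_S=2+(3h+5)$. Lemma~\ref{lem:residues}(iv) and \eqref{eq:crepant} give $2K_S+\Delta\sim(h-1)F$.

At each node of $\Delta$, both residue covers are branched. Gluing them at their ramification points gives an admissible double cover $\widetilde\Delta\to\Delta$. Let $X_u\to S$ be the standard conic bundle supplied by Proposition~\ref{prop:existence}. The Brauer class of its generic fiber has the same residues as $\alpha$, and hence equals $\alpha$. The generic fiber is therefore the conic $y^2-az^2=gw^2$ over $\mathbb C(t,x)$, and $X_u$ is birational to $V_u$.
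\qed

\section{Stable rationality and irrationality}
\label{sec:rationality}

We now view $V_u$ as a surface over $\mathbb C(t)$. The arithmetic input is the following theorem. It was proved with $\mathbb P^3$ in place of $\mathbb P^2$ in \cite[Th\'eor\`eme~1]{BCSS}, and the improvement is due to Shepherd-Barron.

\begin{proposition}[{\cite{BCSS,SB}}]\label{prop:chatelet}
Let $K$ be a field of characteristic zero. Let $P\in K[x]$ be a monic irreducible cubic whose discriminant $d$ is not a square in $K$, and let $W$ be the surface
\[
y^2-dz^2=P(x).
\]
Then $W\times\mathbb P^2_K$ is rational over $K$.
\end{proposition}

\begin{lemma}\label{lem:stable}
For every $u\in\mathbb C(t)$, the variety $V_u\times\mathbb P^2$ is rational.
\end{lemma}
\begin{proof}
Put $K=\mathbb C(t)$, and regard $f$ as a polynomial in $x$ over $K$. It is irreducible by Gauss's lemma. Its discriminant is
\[
108-27t^2=-27a,
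\]
which is not a square in $K$. Substituting $x=u+1/r$, we obtain
\[
f(x)(qx-p)=r^{-4}P_0(r),\qquad P_0(r):=q\,r^3f(u+1/r).
\]
The polynomial $P_0$ has leading coefficient $c=qf(u)\neq0$. It is an irreducible cubic with discriminant $-27aq^4$. Hence
\[
P(r):=c^2P_0(r/c)
\]
is a monic irreducible cubic whose discriminant $d$ equals $a$ modulo squares. After rescaling $y$ and $z$, these substitutions give a $K$-birational map from the generic fiber of $V_u\to\mathbb A^1_t$ to the surface $y^2-dz^2=P(r)$.

By Proposition~\ref{prop:chatelet}, the function field of $V_u\times\mathbb P^2$ is purely transcendental over $K$. It is therefore purely transcendental over $\mathbb C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family-intro}]
Let $X_u\to S$ be the model of Theorem~\ref{thm:model}. By Lemma~\ref{lem:stable}, the product $X_u\times\mathbb P^2$ is rational. The torsion of $H^3(-,\mathbb Z)$ is a stable birational invariant \cite{AM}, so $H^3(X_u,\mathbb Z)$ is torsion-free. A cycle of rational curves has arithmetic genus one, and \eqref{eq:betti} gives $b_3(X_u)=0$. Thus $H^3(X_u,\mathbb Z)=0$.

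If $h(u)\leq0$, then $2K_S+\Delta$ is a negative multiple of $F$ and has no sections. Proposition~\ref{prop:ckpz}(ii) shows that $X_u$ is rational.

If $h(u)\geq1$, then $2K_S+\Delta$ is a nonnegative multiple of $F$, and so it is nef. By \eqref{eq:max},
\[
m(X_u)=\rho_S+2=3h(u)+9.
\]
Corollary~\ref{cor:invariant} shows that $X_u$ is irrational. If $X_{u'}$ is birational to $X_u$, it is irrational too, so $h(u')\geq1$. The same corollary then gives $3h(u')+9=3h(u)+9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-intro}]
Take $u=-t^e$. Then $u(2)=-2^e\neq2$ and $u(-2)=-(-2)^e\neq-2$. Hence $\varepsilon(u)=0$ and $h(u)=e$. All the assertions follow from Theorem~\ref{thm:family-intro}, with $X_e:=X_u$.
\end{proof}

\section{Variation of the birational type}
\label{sec:families}

Recall that a variety is \emph{ruled} if it is birational to $Y\times\mathbb P^1$ for some $Y$. A ruled unirational threefold is rational, because $Y$ is then a unirational surface. Therefore
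\begin{equation}\label{eq:nonruled}
X_u\text{ is not ruled whenever }h(u)\geq1.
\end{equation}
Both remaining corollaries use this fact.

\subsection{A one-parameter family}

The following argument is the specialization method of Matsusaka. It rests on Abhyankar's lemma: a divisor over a smooth variety whose center has codimension at least two is ruled \cite[Theorem~VI.1.2]{Kollar}.

\begin{proposition}\label{prop:variation}
Fix $e\geq2$, and put $u_\lambda:=(\lambda-t^e)/t$. Let $\Lambda$ be the set of $\lambda\in\mathbb C^\times$ with $\varepsilon(u_\lambda)=0$. Then $\Lambda$ is cofinite in $\mathbb C$, and each birational class contains $X_{u_\lambda}$ for at most countably many $\lambda\in\Lambda$.
\end{proposition}
\begin{proof}
Each of the equations $u_\lambda(\pm2)=\pm2$ excludes one value of $\lambda$, so $\Lambda$ is cofinite. For $\lambda\in\Lambda$ we have $h(u_\lambda)=e$. Consider the family of hypersurfaces $\mathcal V\to\mathbb A^1_\lambda$ given by
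\[
y^2-(t^2-4)z^2=(x^3-3x-t)(tx+t^e-\lambda).
\]
Its fibers are integral, and the fiber over $\lambda\neq0$ is $V_{u_\lambda}$. The fiber $\mathcal V_0$ corresponds to the Brauer class
\[
\bigl(a,f\cdot(x+t^{e-1})\bigr)+(a,t).
\]
The second summand vanishes, because $\operatorname{Br}(\mathbb C(t))=0$. Thus $\mathcal V_0$ is birational to the threefold $X_{e-1}$ of Theorem~\ref{thm:main-intro}.

Suppose that $V_{u_\lambda}$ is birational to a fixed smooth projective threefold $Y$ for uncountably many $\lambda\in\Lambda$. Choose a projective closure of $\mathcal V$ over $\mathbb A^1$. The graphs of the birational maps are points of a relative Hilbert scheme, which has countably many components. On each component, being the graph of a birational map is a constructible condition. One of these constructible sets therefore dominates $\mathbb A^1$. Choosing a curve in it and normalizing $\mathbb A^1$ in the function field of that curve, we obtain a smooth curve $T$, a finite surjection $T\to\mathbb A^1$, and a birational map over $T$
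\[
\mathcal V\times_{\mathbb A^1}T\dashrightarrow Y\times T.
\]

Let $o\in T$ lie over $0$. The left-hand side is smooth over $T$ at the generic point of its fiber over $o$. That fiber therefore defines a divisorial valuation of $\mathbb C(Y\times T)$ with residue field $\mathbb C(X_{e-1})$. Since $Y$ is proper, the valuation has a center on $Y\times T$, contained in $Y\times\{o\}$.

If the center is all of $Y\times\{o\}$, then $X_{e-1}$ is birational to $Y$. This contradicts Theorem~\ref{thm:family-intro}, since $h(u_\lambda)=e$. If the center is smaller, Abhyankar's lemma shows that $X_{e-1}$ is ruled. This contradicts \eqref{eq:nonruled}, since $e-1\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uncountable-intro}]
By Proposition~\ref{prop:variation}, the threefolds $X_{u_\lambda}$ with $\lambda\in\Lambda$ represent uncountably many birational classes. Choose one representative of each class. Smooth projective threefolds form only countably many deformation classes, so uncountably many of the representatives lie in the same one. Theorem~\ref{thm:family-intro} gives the remaining properties.
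\end{proof}

\subsection{Tori in the Cremona group}

\begin{proof}[Proof of Corollary~\ref{cor:tori-intro}]
Let $h(u)\geq1$. The standard action of $\mathbb G_m^2$ on the second factor of the rational variety $X_u\times\mathbb P^2$ defines a torus
\[
T_u\subset\operatorname{Bir}(\mathbb P^5)
\]
with field of invariants $\mathbb C(X_u)$.

Suppose that $T_u$ lies in a torus $T'$ of larger dimension. A faithful torus action is generically free, so $T'/T_u$ acts generically freely on a birational model of $X_u$. By Hilbert's Theorem~90, that model is birational to the product of $T'/T_u$ with the quotient. Then $X_u$ is ruled, contrary to \eqref{eq:nonruled}. Thus $T_u$ is maximal.

Conjugate tori have isomorphic fields of invariants. Proposition~\ref{prop:variation} therefore gives uncountably many conjugacy classes among the $T_u$.
\end{proof}

\end{document}
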